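\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\begin{center}
{\bf\Large Finite-Time Blow-up for the Navier--Stokes--Voigt and Euler--Voigt Equations in High Dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the unforced Navier--Stokes--Voigt and Euler--Voigt equations on $\R^d$ have smooth solutions that blow up in finite time, for every sufficiently large $d$. The initial data are Schwartz functions, and both their energy and the lifespan can be arbitrarily small. We first reduce the axisymmetric problem to a scalar nonlocal equation in which the reciprocal of the dimension is a parameter. For the limiting equation we obtain an anisotropic self-similar profile from a planar ordinary differential equation, and we show that it persists in large finite dimensions. We then construct solutions of the full equations that converge to this profile in self-similar variables. Finally, we show that the same argument gives blow-up for the Benjamin--Bona--Mahony equation in high dimensions.
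\end{abstract}

\section{Introduction}

This paper concerns the formation of singularities for the system
\begin{equation}\label{nsv}
(1-\alpha^2\Delta)u_t-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad x\in\R^d,
\end{equation}
where $\alpha>0$ and $\nu\ge0$. It is called the Navier--Stokes--Voigt system when $\nu>0$ and the Euler--Voigt system when $\nu=0$. Its smooth solutions satisfy
\begin{equation}\label{energy}
\frac{d}{dt}\big(\|u\|_{L^2}^2+\alpha^2\|\nabla u\|_{L^2}^2\big)=-2\nu\|\nabla u\|_{L^2}^2 .
\end{equation}
We show that in high dimensions they can nevertheless become unbounded in finite time.

System \eqref{nsv} was studied by Oskolkov \cite{Osk} as a model of viscoelastic fluids. Cao, Lunasin and Titi \cite{CLT} proposed it as a regularization of the Navier--Stokes and Euler equations. In three dimensions it is globally regular, even for $\nu=0$ \cite{CLT,LT}. The energy controls the nonlinearity as long as $H^1\subset L^4$, that is, for $d\le4$; see \cite{IKZ4} for the borderline dimension. For fractional versions of the Voigt term, global existence is likewise known in the range where the energy identity controls the nonlinearity \cite{BLS,IKZ}. To our knowledge, it has been open whether smooth solutions stay smooth once this control is lost, which for \eqref{nsv} happens when $d\ge5$. The same question arises for the Benjamin--Bona--Mahony (BBM) equation
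\begin{equation}\label{bbm}
(1-\Delta)w_t+w_z+ww_z=0,\qquad z=x_d,
\end{equation}
whose multidimensional Cauchy problem is studied in \cite{GW,AG,Bar}.

For the Euler equations, singularities are known for $C^{1,\gamma}$ velocities \cite{Elg,SWZZ}, and smooth examples have been reported recently (see the account in \cite{Ax}). These constructions do not carry over to \eqref{nsv}. The Voigt term destroys the transport of vorticity, and it makes short waves evolve more slowly than long ones. The work closest to ours in its use of the dimension is that of Miller \cite{Mil}, who found that the formal limit $d\to\infty$ of the axisymmetric Euler equations is the Burgers equation; see also \cite{DE}. That limit is singular, and \cite{Mil} does not obtain blow-up in a finite dimension.

Our main result, Theorem \ref{main}, states that there is a $d_0$ such that \eqref{nsv} has blowing-up solutions with Schwartz data for all $d\ge d_0$, $\alpha>0$ and $\nu\ge0$. Theorem \ref{mainbbm} is the corresponding statement for \eqref{bbm}. Write $x=(y,z)\in\R^k\times\R$ and $s=|y|^2/(2k)$. As $k\to\infty$, the Laplacian in $y$ becomes $\partial_s$. For a flow concentrated in a slender region around the $z$-axis, the axial velocity is then formally governed by
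\begin{equation}\label{limit}
w_{st}=ww_z .
\end{equation}
We find a self-similar solution of \eqref{limit} whose radius is $(T-t)^{1/2}$ and whose length is $(T-t)^{9/20}$. The slender problem loses one $z$-derivative, so we work with functions analytic in a strip in $z$. In such a space the self-similar rescaling gains one derivative. The gain dominates the loss because the inverse of $\partial_s$ is a Volterra operator, whose norm is small in a suitably weighted space.

Several ingredients come from earlier work. Letting derivatives act on a convolution kernel, so that the equation becomes an ordinary differential equation for bounded functions, goes back to \cite{BBM}. Weighted maximum-norm bounds for such kernels are used in \cite{BPS,EEE}. Near $z=0$ our profile is a stagnation-point flow of the type in \cite{GFD}, and anisotropic profiles selected by a high-order Taylor coefficient appear in \cite{CGM}. Our Fourier norms are analytic versions of those in \cite{LL}. Passing from a profile to finite-energy data through stability of finite codimension is a familiar strategy; see for instance \cite{MRRS}. The proof uses no computer assistance. It does not give a value of $d_0$, and the dimensions $5\le d<d_0$ remain open.

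The plan of the paper is the following. Section \ref{s2} introduces the function spaces and states the basic estimates. Section \ref{s3} reduces \eqref{nsv} to a scalar equation. The profile is constructed in Section \ref{s4}, and solutions converging to it in Section \ref{s5}. The blow-up theorems are proved in Section \ref{s6}. Two appendices contain the proofs of the technical lemmas.

As for notation, $C_b$ is the space of bounded continuous functions, $H^\infty=\bigcap_mH^m$, and $C$ denotes a positive constant that may change from line to line. The substitution $u\mapsto\alpha u(x/\alpha,t)$ only changes the value of $\nu$, so we take $\alpha=1$ in all proofs.

\section{Function Spaces and Preliminary Lemmas}\label{s2}

This section collects the estimates on which the construction rests. Their proofs are in Appendix \ref{appA}.

Put $e_q(s)=(1+s)^{-q}$. Let $B_q$ be the space of continuous complex functions $f$ on $[0,\infty)$ with $f/e_q\to0$ at infinity, normed by $|f|_q=\sup|f|/e_q$. We write $B=B_{3/2}$. For $0\le\kappa\le1/8$ define
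\[
Mf(s)=\int_0^1f(\vartheta^\kappa s)\,d\vartheta,\qquad If(s)=\int_s^\infty f .
\]
Then $(1+\kappa s\partial_s)Mf=f$, and $M=1$ when $\kappa=0$.

When $\kappa=2/k$ with $k$ an integer, we regard functions of $s=|y|^2/(2k)$ as radial functions on $\R^k$, and we set $L=\Delta_y=\partial_s+\kappa s\partial_s^2$. For $\lambda>0$ the operator $J_\lambda=\lambda(\lambda-L)^{-1}$ is convolution with a radial probability density on $\R^k$. We put $J_0=0$. Every statement involving $J_\lambda$ refers to these values of $\kappa$.

For $\Lambda\ge1$ we also use the weight
\[
\rho=e_{3/2}\exp(2\Lambda e_{1/2}),
\]
which gives the equivalent norm $\sup|f|/\rho$ on $B$. Whenever $\rho$ is used we assume that
\begin{equation}\label{kL}
\kappa(\Lambda+3)\le1/2 .
\end{equation}

\begin{lemma}\label{l1}
\begin{enumerate}
\item[(i)] For $0\le q\le3$ the norm of $M$ on $B_q$ is at most $2$. The operator $I$ is bounded from $B_3$ to $B_2$ and compact from $B_3$ to $B$.
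\item[(ii)] $J_\lambda$ is a contraction on $B$ and on $B_2$, and $|J_\lambda f|_{3/2}\le\min(1,\sqrt\lambda)\,|f|_2$.
\item[(iii)] We have
\[
J_\lambda\rho\le\rho,\quad M\rho\le2\rho,\quad M(e_{3/2}\rho)\le2e_{3/2}\rho,\quad I(e_{3/2}\rho)\le\rho/\Lambda,
\]
and $\rho(\vartheta s)\le\vartheta^{-\Lambda-3/2}\rho(s)$ for $0<\vartheta\le1$.
\end{enumerate}
\end{lemma}

Given $\delta>0$, let $X_j$ be the Banach space of real functions $v(s,z)=\int e^{i\xi z}\hat v(\xi)(s)\,d\xi$, where $\hat v$ is a strongly measurable $B$-valued function and
\[
\|v\|_j=\int(1+|\xi|)^je^{\delta|\xi|}\,|\hat v(\xi)|_{3/2}\,d\xi<\infty .
\]
We write $\|v\|_{j,\rho}$ for the equivalent norm in which $|\cdot|_{3/2}$ is replaced by $\sup|\cdot|/\rho$. The projection onto the frequencies $|\xi|>n$ is denoted by $Q_n$.

The nonlinear terms will be expressed through the bilinear operators
\begin{gather*}
F(v,w)=IM\partial_z(vw),\qquad G(v,w)=I(v\,Mw_z),\qquad N=G-F,\\
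H(v,w)=I\big(2w_z\,Mv_z-(1-\kappa/2)\,Mv_z\,Mw_z\big).
\end{gather*}
For parameters $0<\lambda_0\le\epsilon^2\le1$ put $\lambda_1=\epsilon^2\xi^2$ and $\lambda=\lambda_0+\lambda_1$. We define a bilinear operator $E=E_1+E_2$ and a linear operator $A$ by
\begin{equation}\label{EA}
\begin{gathered}
\hat E_1=J_\lambda\Big(-\hat N+\frac{\lambda_1}{\lambda}(1-J_{\lambda_1})(\hat F-2\hat G)\Big),\qquad
\hat E_2=-\frac{i\epsilon^2\xi}{\lambda}J_\lambda(1-J_{\lambda_1})\hat H,\\
\widehat{Av}=-\nu\Big(1-\frac{\lambda_0}{\lambda}J_\lambda\Big)\hat v .
\end{gathered}
\end{equation}
By Lemma \ref{l1}, the norm of $A$ on $X_0$ is at most $2\nu$. Finally, let $K_Wv=N(W,v)+N(v,W)$.

\begin{lemma}\label{l2}
The following hold, with $C$ independent of $\kappa$, $\lambda_0$ and $\epsilon$.
\begin{enumerate}
\item[(i)] $\|N(v,w)\|_0+\|E(v,w)\|_0\le C(\|v\|_1\|w\|_0+\|v\|_0\|w\|_1)$.
\item[(ii)] $\|E(v,w)\|_0\le C\epsilon\|v\|_2\|w\|_2$ and $\|E_2(v,w)\|_0\le C\epsilon\|v\|_1\|w\|_1$.
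\item[(iii)] With $\theta=8\|W\|_1/\Lambda$,
\[
\|K_Wv\|_{0,\rho}\le\theta\|v\|_{1,\rho},\qquad \|E_1(W,v)+E_1(v,W)\|_{0,\rho}\le4\theta\|v\|_{1,\rho}.
\]
\item[(iv)] If $W\in X_1$, then $K_W(1-Q_n)$ is compact on $X_0$.
\end{enumerate}
\end{lemma}

We next introduce the scaling. Throughout the paper,
\[
c=\tfrac9{20},\qquad |a-\tfrac{31}{20}|+|b-1|\le\tfrac1{200},\qquad \omega=a+c-b .
\]
In particular, $a-3b/2$, $b/2-c$ and $\omega$ all exceed $1/25$. The operator $-\cD$, where $\cD=a+bs\partial_s+cz\partial_z$, generates the strongly continuous semigroup
\[
S(\sigma)v=e^{-a\sigma}v(e^{-b\sigma}s,e^{-c\sigma}z)
\]
on $X_0$.

\begin{lemma}\label{l3}
Uniformly in $a$ and $b$,
\[
\|S(\sigma)v\|_0\le e^{-\sigma/25}\|v\|_0,\qquad\int_0^\infty e^{\sigma/50}\|S(\sigma)v\|_1\,d\sigma\le C\|v\|_0 .
\]
Moreover, if $C_*=2/(c\delta)$ and $n\ge1+2\Lambda C_*$, then
\begin{equation}\label{high}
\int_0^\infty e^{\sigma/50}\|Q_nS(\sigma)v\|_{1,\rho}\,d\sigma\le C_*\|v\|_{0,\rho}.
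\end{equation}
\end{lemma}

In particular, $\cD^{-1}=\int_0^\infty S(\sigma)\,d\sigma$ is bounded from $X_0$ to $X_1$.

\begin{remark}
The constant $C_*$ does not depend on $\Lambda$, while $\theta\to0$ as $\Lambda\to\infty$. We can therefore arrange that
\begin{equation}\label{small}
\theta C_*\le1/32 .
\end{equation}
This inequality will allow us to absorb the loss of a derivative in Lemma \ref{l2}.
\end{remark}

\section{The Full and Reduced Cauchy Problems}\label{s3}

Let $\beta$ be the kernel of $(1-\Delta)^{-1}$ on $\R^d$. Let $\Gamma$ be the kernel of $(1-\Delta)^{-1}\mathbb P\dv$, where $\mathbb P$ is the Leray projection. The part of $\Gamma$ at frequency $2^j$ has $L^1$ norm at most $C2^{-|j|}$, so $\Gamma\in L^1$. System \eqref{nsv} takes the form
\begin{equation}\label{ode}
u_t=\mathcal B(u):=-\Gamma*(u\otimes u)-\nu(u-\beta*u).
\end{equation}
The following local theory is standard.

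\begin{theorem}\label{local}
For $u_0\in C_b$, equation \eqref{ode} has a unique maximal solution $u\in C^1([0,T^*),C_b)$. If $u_0\in H^\infty$ is divergence free, then $u\in C^\infty([0,T^*),H^\infty)$ and $u$ solves \eqref{nsv}.
\end{theorem}

\begin{proof}
The map $\mathcal B$ is a continuous quadratic polynomial on $C_b$, and also on $H^m$ for $m>d/2$. Picard's theorem applies in both spaces, and the two solutions agree by uniqueness in $C_b$. Since $\|\mathcal B(u)\|_{H^m}\le C(1+\|u\|_{L^\infty})\|u\|_{H^m}$, Gronwall's inequality shows that the $H^m$ solution exists on all of $[0,T^*)$.
\end{proof}

Now let $d=k+1$ and $\kappa=2/k$, with $k\ge16$. To a function $w(s,z)$ we associate the axisymmetric field without swirl
\[
U[w]=\Big(-\frac yk\,Mw_z,\ w\Big).
\]
The reduced problem is
\begin{equation}\label{red}
w_t=N(w,w)+E(w,w)+Aw,\qquad\lambda_0=\epsilon=1 .
\end{equation}

\begin{lemma}\label{l4}
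Suppose that $w\in C([0,T'],X_1)$ for some $\delta>0$, and that $w$ solves \eqref{red} in integrated form. Then $u=U[w]$ is divergence free, belongs to $C([0,T'],C_b)$, and solves \eqref{ode}.
\end{lemma}

\begin{proof}
Put $\psi=Mw_z$. We have $|u|\le C\|w\|_1(1+|y|)^{-2}$, which gives the continuity in time. For radial $f$,
\[
\dv_y(yf)=k(1+\kappa s\partial_s)f,\qquad\nabla_yIf=-yf/k
\]
in the sense of distributions. Hence $\dv u=0$, $\dv_y(yf)=-kLIf$ and $LIMf=-f$. From $\kappa s\psi_s=w_z-\psi$ we also get
\[
\dv_y(\psi^2\,y\otimes y)=ky\big(2\psi w_z-(1-1/k)\psi^2\big).
\]
Evaluating all bilinear operators at $(w,w)$, we obtain
\[
e_z\cdot\dv(u\otimes u)=LN,\qquad\dv\dv(u\otimes u)=-L\big(\partial_z(F-2G)+H\big),
\]
where $e_z$ is the axial unit vector. Consequently $\mathcal B_z=e_z\cdot\mathcal B(u)$ satisfies
\begin{equation}\label{Bz}
\Delta(1-\Delta)\mathcal B_z=-\Delta LN-\partial_zL\big(\partial_z(F-2G)+H\big)+\nu\Delta^2w .
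\end{equation}
Since $(\lambda-L)^{-1}(-L)=1-J_\lambda$, the definitions \eqref{EA} show that the right-hand side of \eqref{red} also satisfies \eqref{Bz}. The difference of these two functions is bounded, and its Fourier transform is supported at the origin. It is therefore constant. It tends to zero as $|y|\to\infty$, so it vanishes.

It follows that $u(t)-u(0)-\int_0^t\mathcal B(u)\,dt'$ has zero axial component. This field is continuous, divergence free and $O(k)$-equivariant. For each $z$ it is thus a radial field on $\R^k$ with zero flux through every sphere centred at the origin, and so it is zero.
\end{proof}

We pass to self-similar variables. For $\sigma_0\ge0$ and $\sigma\ge0$ set
\begin{equation}\label{scale}
\begin{gathered}
R=e^{\sigma_0+\sigma},\qquad T=e^{-\omega\sigma_0}/\omega,\qquad t=T-R^{-\omega}/\omega,\\
w(s,z,t)=R^aV(R^bs,R^cz,\sigma).
\end{gathered}
\end{equation}
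Under this substitution $F$, $G$ and $w_t$ acquire the factor $R^{a+\omega}$, while $H$ acquires $R^{a+\omega+c}$. The operators $L$ and $\partial_z$ acquire $R^b$ and $R^c$. Therefore \eqref{red} becomes
\begin{equation}\label{resc}
V_\sigma+\cD V=N(V,V)+E(V,V)+R^{-\omega}AV,\qquad\lambda_0=R^{-b},\quad\epsilon=R^{c-b/2}.
\end{equation}
We understand \eqref{resc}, and similar equations below, through Duhamel's formula for $S(\sigma)$. This formula corresponds to the integrated form of \eqref{red}. With $\epsilon_0=e^{(c-b/2)\sigma_0}$ we have
\begin{equation}\label{eps}
R^{-\omega}\le\epsilon\le\epsilon_0e^{-\sigma/25}.
\end{equation}

\section{The Self-Similar Profile}\label{s4}

As $\sigma\to\infty$, equation \eqref{resc} formally reduces to an autonomous one. The goal of this section is to solve the corresponding stationary problem
\begin{equation}\label{prof}
W=\cD^{-1}N(W,W)
\end{equation}
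for small $\kappa$, with $a$ and $b$ among the unknowns.

We begin with $\kappa=0$ and $(a,b)=(31/20,1)$. Then $a=2-c$ and $N(W,W)=-I(WW_z)$. We look for a solution
\begin{equation}\label{W0}
W_0(s,z)=-z\,e_2(s)\,h(\zeta),\qquad\zeta=z\,e_c(s).
\end{equation}
By homogeneity in $(1+s,z)$ we have $\cD W_0=-\partial_sW_0$. For a decaying $W_0$, equation \eqref{prof} is therefore equivalent to $\partial_s^2W_0+W_0\partial_zW_0=0$, that is, to
\begin{equation}\label{h}
c^2h''+(5c-h)h'+h(6-h)=0,\qquad{}'=\zeta\frac{d}{d\zeta}.
\end{equation}
The next two lemmas are proved in Appendix \ref{appB}.

\begin{lemma}\label{l5}
Equation \eqref{h} has an even, real analytic solution on $\R$ with $h=6-\zeta^{20}+O(\zeta^{40})$ near $0$ and $|h|+|h'|=O(|\zeta|^{-4})$ at infinity. There is a $\delta_1>0$ such that the function \eqref{W0} and $s\partial_sW_0$ belong to $X_1$ with $\delta=\delta_1$.
\end{lemma}

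Thus $W_0$ solves \eqref{prof} for $\kappa=0$, and
\begin{equation}\label{taylor}
W_0=-6e_2\,z+e_{11}\,z^{21}+O(z^{41}).
\end{equation}
The linearization at $W_0$ will be analysed through the operators
\[
T_lf=(\mu_l+s\partial_s)f-6(l+1)I(e_2f),\qquad\mu_l=2+c(l-1),\qquad l=0,1,2,\dots,
\]
acting on functions $f\in B\cap C^1(0,\infty)$ with $sf'\in B$.

\begin{lemma}\label{l6}
The operator $T_l$ is injective unless $l=1$ or $l=21$. The kernel of $T_1$ is spanned by $e_2-2e_3$, and that of $T_{21}$ by $e_{11}$. In both cases no nonzero element of the kernel lies in the range.
\end{lemma}

\begin{theorem}\label{profile}
Let $\delta=\delta_1$. For all sufficiently small $\kappa>0$, equation \eqref{prof} has a solution $(W,a,b)\in X_1\times\R^2$. These solutions converge to $(W_0,31/20,1)$ as $\kappa\to0$.
\end{theorem}

\begin{proof}
Let $\Phi_\kappa(W,a,b)=W-\cD^{-1}N(W,W)$, which takes values in $X_1$, and let $P_0=(W_0,31/20,1)$. We display the dependence of $K_W$ on $\kappa$ by a superscript and abbreviate $K=K^0_{W_0}$. Thus $Kv=-I\partial_z(W_0v)$.

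\emph{Step 1: Differentiability.} Since $s\partial_sIf=-sf$, the bilinear map $s\partial_sN$ is bounded from $X_1\times X_1$ to $X_0$, uniformly in $\kappa$. Let $\widetilde\cD$ correspond to the exponents $(a+\dot a,b+\dot b)$. Dilations in $s$ commute with $S(\sigma)$, so
\begin{equation}\label{res}
\widetilde\cD^{-1}g-\cD^{-1}g=-\widetilde\cD^{-1}\cD^{-1}(\dot a+\dot b\,s\partial_s)g
\end{equation}
whenever $g$ and $s\partial_sg$ belong to $X_0$. Such $g$ are dense, and hence $\cD^{-1}:X_0\to X_1$ is strongly continuous in $(a,b)$. It follows that $\Phi_\kappa$ is of class $C^1$, with
\[
D\Phi_\kappa(W,a,b)(v,\dot a,\dot b)=v-\cD^{-1}K^\kappa_Wv+\cD^{-2}(\dot a+\dot b\,s\partial_s)N(W,W).
\]

Next we let $\kappa\to0$. The identity $(M-1)f=-\kappa s\partial_sMf$ and an integration by parts give
\[
I\big(g\,(M-1)f\big)=\kappa\big(sg\,Mf+I((sg)_s\,Mf)\big).
\]
We apply this with $g=1$, $f=\partial_z(W_0v)$, and with $g=W_0$, $f=v_z$. We also use $(M-1)\partial_zW_0=-\kappa M(s\partial_s\partial_zW_0)$. Since $s\partial_sW_0\in X_1$, we find that $K^\kappa_{W_0}-K=O(\kappa)$ as an operator from $X_1$ to $X_0$. Likewise, $N(W_0,W_0)$ and $s\partial_sN(W_0,W_0)$ differ from their values at $\kappa=0$ by $O(\kappa)$ in $X_0$. Together with \eqref{res}, this shows that $\Phi_\kappa(P_0)\to0$, and that $D\Phi_\kappa(P)\to D\Phi_0(P_0)$ in operator norm as $(\kappa,P)\to(0,P_0)$.

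\emph{Step 2: The index.} Choose $\Lambda$ so that \eqref{small} holds for $W_0$, and take $n$ as in Lemma \ref{l3}. By Lemma \ref{l2}(iii) and \eqref{high}, the operator $KQ_n\cD^{-1}$ has norm at most $1/32$ with respect to $\|\cdot\|_{0,\rho}$. A Neumann series shows that $1-\cD^{-1}KQ_n$ is invertible on $X_1$. The operator $\cD^{-1}K(1-Q_n)$ is compact by Lemma \ref{l2}(iv). Hence $D\Phi_0(P_0):X_1\times\R^2\to X_1$ is Fredholm of index $2$.

\emph{Step 3: The kernel.} An element $(v,\dot a,\dot b)$ of the kernel satisfies
\begin{equation}\label{ker}
(\cD-K)v+(\dot a+\dot b\,s\partial_s)W_0=0 .
\end{equation}
The Taylor coefficients $v_l(s)$ of $v$ at $z=0$ belong to $B$. They lie in the domain of $T_l$, because $v\in\cD^{-1}X_0$. By \eqref{taylor}, if $v_j=0$ for all $j<l$, then the coefficient of $z^l$ in $(\cD-K)v$ is $T_lv_l$.

Put $Y_1=(1+s\partial_s)W_0$ and $Y_2=(z\partial_z-1)W_0$. The equation $\cD W=-I(WW_z)$ is invariant under $W\mapsto rW(rs,z)$, so $(\cD-K)Y_1=0$. Moreover,
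\[
Y_1=6(e_2-2e_3)z+\cdots,\qquad Y_2=20e_{11}z^{21}+\cdots .
\]
We also have $(\cD-K)W_0=-\cD W_0$ and $\cD W_0=W_0+Y_1+cY_2$. With $\gamma=\dot a-\dot b$ and $\tilde v=v-\gamma W_0$, equation \eqref{ker} becomes
\[
(\cD-K)\tilde v=(\gamma-\dot b)Y_1+c\gamma Y_2 .
\]
We compare Taylor coefficients and use Lemma \ref{l6}. Order $0$ gives $\tilde v_0=0$. Order $1$ gives $\gamma=\dot b$, and after subtracting a multiple of $Y_1$ from $\tilde v$ we have $\tilde v_1=0$. The coefficients of orders $2,\dots,20$ then vanish one after another. Order $21$ reads $T_{21}\tilde v_{21}=20c\gamma e_{11}$, so $\gamma=0$.

Therefore $\dot a=\dot b=0$ and $(\cD-K)v=0$. If in addition $v_1(0)=v_{21}(0)=0$, the same induction shows that every $v_l$ vanishes. Then $v=0$, since $v$ is analytic in $z$. The kernel thus has dimension at most $2$, and by Step 2 the operator $D\Phi_0(P_0)$ is surjective.

\emph{Step 4: Conclusion.} Let $\mathcal R$ be a bounded right inverse of $D\Phi_0(P_0)$. By Step 1, for every sufficiently small $r>0$ and all $\kappa\le\kappa(r)$, the map $q\mapsto q-\Phi_\kappa(P_0+\mathcal Rq)$ is a contraction of the ball of radius $r$ in $X_1$. Its fixed point gives the required solution.
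\end{proof}

\section{The Rescaled Problem}\label{s5}

We now construct solutions of \eqref{resc} that converge to the profile. From here on $\delta=\delta_1/2$, so that the profiles of Theorem \ref{profile} are bounded in $X_2$ as $\kappa\to0$.

The constants are chosen in the following order. We first fix $\Lambda$ so that \eqref{small} holds for all these profiles. We then fix any integer $k$ so large that $\kappa=2/k$ satisfies \eqref{kL}, Theorem \ref{profile} applies, and $W\ne0$. We write $K=K_W$. The constants below may depend on $k$, $\Lambda$ and $\nu$, but not on $\sigma_0$.

Let $\cS$ be the space of real finite sums of functions $\varphi(z)(f+\kappa sf')(s)$, where $\hat\varphi\in C_c^\infty(\R)$ and $f\in C_c^\infty([0,\infty))$. For $w\in\cS$ the field $U[w]$ is a Schwartz function.

The space $\cS$ is dense in $X_0$. Indeed, for $g\in C_c^\infty([0,\infty))$ the function $Mg$ is smooth, and it is a multiple of $s^{-1/\kappa}$ for large $s$. If $\chi$ is a smooth cut-off and $f=\chi(s/r)Mg$, then $f+\kappa sf'\to g$ in $B$ as $r\to\infty$.

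For $0<\eta\le1/50$, let $\cF$ and $\cY$ be the spaces of measurable, respectively continuous, functions from $[0,\infty)$ to $X_0$ with finite norms
\[
\|f\|_{\cF}=\int_0^\infty e^{\eta\sigma}\|f\|_{0,\rho}\,d\sigma,\qquad
\|v\|_{\cY}=\sup_\sigma e^{\eta\sigma}\|v\|_0+\int_0^\infty e^{\eta\sigma}\|v\|_1\,d\sigma .
\]

\begin{lemma}\label{l7}
There are $\eta\in(0,1/50)$, a finite-dimensional subspace $Z\subset\cS$ and a bounded linear map $\cG:X_0\times\cF\to\cY$ such that $v=\cG(v_0,f)$ satisfies
\[
v_\sigma+\cD v=Kv+f,\qquad v(0)-v_0\in Z .
\]
Moreover, there is an $m$ such that
\begin{equation}\label{Qm}
\int_0^\infty e^{\eta\sigma}\|Q_m\cG(0,f)\|_{1,\rho}\,d\sigma\le2C_*\|f\|_{\cF}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof $*$ denotes convolution in $\sigma$. Take $n$ as in Lemma \ref{l3}, and let $\eta\le1/50$ be arbitrary at first. That lemma shows that $(v_0,f)\mapsto Sv_0+S*f$ is bounded from $X_0\times\cF$ to $\cY$. By Lemma \ref{l2}(iii), \eqref{high} and \eqref{small}, the map $f\mapsto KQ_nS*f$ has norm at most $1/32$ on $\cF$. Hence
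\begin{equation}\label{S1}
v=Sv_0+S*(KQ_nv+f)
\end{equation}
has a unique solution in $\cY$, and it depends boundedly on $(v_0,f)$. For $f=0$ and $\eta=1/50$ this defines a strongly continuous semigroup $S_1$ on $X_0$ with $\|S_1(\sigma)\|\le Ce^{-\sigma/50}$. By Fubini's theorem, the solution for general $f$ is $S_1v_0+S_1*f$.

Add the compact operator $K(1-Q_n)$ to the generator of $S_1$, and call the resulting semigroup $S_2$. The difference $S_2(1)-S_1(1)$ is compact. Consequently the spectrum of $S_2(1)$ outside the closed disc of radius $e^{-1/50}$ consists of isolated eigenvalues of finite multiplicity (see \cite[Sections IV.1--IV.2]{EN}). Fix $\eta\in(0,1/50)$ such that the circle of radius $e^{-\eta}$ does not meet the spectrum. Let $\Pi$ be the spectral projection for the exterior of this circle. It is real and has finite rank, and $S_2$ extends to a group on its range. For some $\eta'>0$ and all $\sigma\ge0$,
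\[
\|S_2(\sigma)(1-\Pi)\|\le Ce^{-(\eta+\eta')\sigma},\qquad\|S_2(-\sigma)\Pi\|\le Ce^{(\eta-\eta')\sigma}.
\]

Since $\cS$ is dense, it contains a subspace $Z$ that $\Pi$ maps bijectively onto $\Pi X_0$. Given $(v_0,f)$, determine $v_Z\in Z$ from
\[
\Pi(v_0+v_Z)=-\int_0^\infty S_2(-\sigma)\Pi f(\sigma)\,d\sigma ,
\]
and put $\cG(v_0,f)=v=S_2(v_0+v_Z)+S_2*f$. Then
\[
\Pi v(\sigma)=-\int_\sigma^\infty S_2(\sigma-\sigma')\Pi f(\sigma')\,d\sigma',
\]
and the two semigroup bounds give $\|v\|_{\cF}\le C(\|v_0\|_0+\|f\|_{\cF})$. The function $v$ solves \eqref{S1} with datum $v_0+v_Z$ and forcing $K(1-Q_n)v+f\in\cF$. This proves that $\cG$ is bounded into $\cY$.

It remains to prove \eqref{Qm}. Let $\ell_m$ be the best constant in that inequality in place of $2C_*$. It is finite and nonincreasing in $m$. Let $v=\cG(0,f)$. For large $m$ we have $Q_mS(\sigma)Z=\{0\}$, so that $Q_mv=Q_mS*Q_m(Kv+f)$. Frequencies add in a product, and therefore
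\[
Q_mKv=Q_mKQ_{m/2}v+Q_mK_{Q_{m/2}W}(1-Q_{m/2})v .
\]
By \eqref{high} and Lemma \ref{l2}(iii),
\[
\ell_m\le C_*\big(1+\theta\ell_{m/2}+C\|Q_{m/2}W\|_1\big).
\]
Letting $m\to\infty$ and using \eqref{small}, we get $\lim\ell_m\le\frac{32}{31}C_*$.
\end{proof}

\begin{theorem}\label{stab}
For all sufficiently large $\sigma_0$, equation \eqref{resc} has a solution $V$ on $[0,\infty)$ with $V-W\in\cY$. As $\sigma_0$ varies, $V(0)$ stays in a bounded subset of a fixed finite-dimensional subspace of $\cS$.
\end{theorem}

\begin{proof}
Choose $\phi\in\cS$ such that $v_0=\phi-W$ is small in $X_0$, and seek $V=W+v$ with $v=\cG(v_0,f)$. In view of \eqref{prof}, it suffices to solve
\begin{equation}\label{fix}
f=\mathcal Ev+(N+E)(v,v)+f_0,
\end{equation}
where
\[
\mathcal Ev=E(W,v)+E(v,W)+R^{-\omega}Av,\qquad f_0=E(W,W)+R^{-\omega}AW .
\]
Lemma \ref{l2}(ii) and \eqref{eps} give $\|f_0\|_{\cF}\le C\epsilon_0$. By Lemma \ref{l2}(i), the maps $\mathcal E:\cY\to\cF$ and $N+E:\cY\times\cY\to\cF$ are bounded uniformly in $\sigma_0$.

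The main point is to estimate $\mathcal E\cG(0,f)$. Split $\cG(0,f)$ by the projection $Q_m$ of Lemma \ref{l7}. By Lemma \ref{l2}(iii) and \eqref{Qm}, the $E_1$ terms applied to the high-frequency part contribute at most
\[
4\theta\cdot2C_*\|f\|_{\cF}\le\tfrac14\|f\|_{\cF}.
\]
The $E_2$ terms applied to that part contribute at most $C\epsilon_0\|f\|_{\cF}$, by Lemma \ref{l2}(ii). The same bound holds for the $E$ terms applied to the low-frequency part, on which $\|\cdot\|_2\le(1+m)^2\|\cdot\|_0$. It also holds for the term with $A$, by \eqref{eps}. Hence $\|\mathcal E\cG(0,f)\|_{\cF}\le\frac12\|f\|_{\cF}$ for large $\sigma_0$.

On the ball $\|f\|_{\cF}\le r$, the right-hand side of \eqref{fix} therefore has norm at most
\[
\tfrac12r+C(\|v_0\|_0+\epsilon_0)+C(r+\|v_0\|_0)^2,
\]
and Lipschitz constant at most $\frac12+C(r+\|v_0\|_0)$. We fix a small $r$, then fix $\phi$ with $\|v_0\|_0$ much smaller than $r$, and finally take $\sigma_0$ large. The contraction principle solves \eqref{fix}. The value $V(0)$ lies in $\phi+Z$, and it is bounded because $\cG$ is.
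\end{proof}

\section{Blow-up}\label{s6}

We can now state and prove the main results.

\subsection{The Voigt equations}

\begin{theorem}\label{main}
There is an integer $d_0$ with the following property. Let $d\ge d_0$, $\alpha>0$, $\nu\ge0$ and $\varepsilon>0$. Then there is a divergence-free Schwartz field $u_0$ on $\R^d$, axisymmetric without swirl and with $\|u_0\|_{H^1}<\varepsilon$, such that the solution $u\in C^\infty([0,T),H^\infty)$ of \eqref{nsv} blows up at a time $T<\varepsilon$. More precisely, as $t\to T^-$,
\begin{equation}\label{asy}
(T-t)^{\gamma_0}\,u\big((T-t)^{\gamma_1}y,\,(T-t)^{\gamma_2}z,\,t\big)\longrightarrow\big(0,\Psi(y,z)\big)
\end{equation}
uniformly on $\R^d$, where $\Psi\in C_b$ is not identically zero. The exponents are positive, depend only on $d$, and satisfy
\[
(\gamma_0,\gamma_1,\gamma_2)\to\big(\tfrac{31}{20},\tfrac12,\tfrac9{20}\big)\quad\text{as }d\to\infty .
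\]
In particular, $(T-t)^{\gamma_0}\|u(t)\|_{L^\infty}$ has a finite positive limit.
\end{theorem}

\begin{proof}
Let $k=d-1$ be as in Section \ref{s5}. The lower bound imposed there on $k$ does not involve $\nu$. Take $V$ from Theorem \ref{stab} and define $w$ by \eqref{scale}. On each interval $[0,T']$ with $T'<T$, the function $w$ is continuous with values in $X_1$ for some smaller $\delta$, and it solves \eqref{red}. By Lemma \ref{l4}, $u=U[w]$ solves \eqref{ode} on $[0,T)$. Its initial value is a divergence-free Schwartz field, because $V(0)\in\cS$. By Theorem \ref{local}, $u$ is the smooth solution of \eqref{nsv} with this initial value.

In the variables $Y=R^{b/2}y$ and $z'=R^cz$,
\begin{equation}\label{uV}
u=R^a\Big(-\epsilon\,\frac Yk\,MV_{z'},\ V\Big).
\end{equation}
Here $|Y|\,|MV_{z'}|\le C\|V\|_0$, $\epsilon\to0$ and $\|V-W\|_0\le Ce^{-\eta\sigma}$. Since $R^{-\omega}=\omega(T-t)$, we obtain \eqref{asy} with
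\[
(\gamma_0,\gamma_1,\gamma_2)=\frac1\omega\Big(a,\frac b2,c\Big)
\]
and with $\Psi$ a rescaling of $W$. The limits of the exponents follow from Theorem \ref{profile}.

Finally, \eqref{uV} and the last assertion of Theorem \ref{stab} give
\[
\|u_0\|_{H^1}\le C\exp\big((a+b/2-kb/4-c/2)\sigma_0\big).
\]
The exponent is negative for $k\ge16$. Thus both $\|u_0\|_{H^1}$ and $T=e^{-\omega\sigma_0}/\omega$ tend to zero as $\sigma_0\to\infty$.
\end{proof}

\begin{remark}
The identity \eqref{energy} holds on $[0,T)$, so the energy stays small up to the singular time. The initial data are tuned within the finite-dimensional space $Z$. We do not claim that the blow-up is stable under arbitrary perturbations.
\end{remark}

\subsection{The BBM equation}

\begin{theorem}\label{mainbbm}
For every sufficiently large $d$ and every $\varepsilon>0$, there is a real Schwartz function $w_0$ on $\R^d$ with $\|w_0\|_{H^1}<\varepsilon$ such that the solution $w\in C^\infty([0,T),H^\infty)$ of \eqref{bbm} blows up at a time $T<\varepsilon$. Moreover, $(T-t)^{\gamma}\|w(t)\|_{L^\infty}$ has a finite positive limit, where $\gamma=\gamma(d)\to31/20$ as $d\to\infty$.
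\end{theorem}

\begin{proof}
Equation \eqref{bbm} reads $w_t=-(\partial_z\beta)*(w+w^2/2)$ with $\partial_z\beta\in L^1$, so the analogue of Theorem \ref{local} holds. For functions of $(s,z)$ we have $ww_z=-\frac12LF(w,w)$. Hence \eqref{bbm} takes the form \eqref{red}, and rescales to \eqref{resc}, if we redefine
\[
N=-\tfrac12F,\qquad\hat E_1=-J_\lambda\hat N,\qquad E_2=0,\qquad\widehat{Av}=-\frac{i\sqrt{\lambda_0}\,\epsilon\xi}{\lambda}J_\lambda\hat v .
\]
The new operator $A$ has norm at most $1/2$ on $X_0$. The proof of Lemma \ref{l2} applies to the new $N$ and $E$. At $\kappa=0$ we still have $N(W,W)=-I(WW_z)$ and $Kv=-I\partial_z(W_0v)$. The proofs of Theorems \ref{profile} and \ref{stab} therefore apply unchanged, and we conclude as in Theorem \ref{main}.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{l1}, \ref{l2} and \ref{l3}}\label{appA}

\subsection{Proof of Lemma \ref{l1}}

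If a positive function $\varphi$ satisfies $0\le-s\varphi'/\varphi\le q$, then $\varphi(\vartheta s)\le\vartheta^{-q}\varphi(s)$ for $\vartheta\le1$. Hence $M\varphi\le\varphi/(1-\kappa q)$ when $\kappa q<1$. Taking $\varphi=e_q$ gives the bound for $M$ in (i), and dominated convergence shows that $M$ preserves the condition at infinity. Since $Ie_3=e_2/2$ and $(If)'=-f$, the statements about $I$ follow from the Arzel\`a--Ascoli theorem.

For $q=3/2$ and $q=2$ we compute
\[
-Le_q\ge q\big(1-\kappa(q+1)\big)e_{q+1}\ge e_{q+1}.
\]
The operator $(\lambda-L)^{-1}$ preserves positivity, so $J_\lambda e_q\le e_q$. It maps compactly supported functions to exponentially decaying ones, so it preserves $B_q$. Furthermore,
\[
(\lambda-L)e_{3/2}\ge\lambda e_{3/2}+e_{5/2}\ge2\sqrt\lambda\,e_2,
\]
which gives $J_\lambda e_2\le\sqrt\lambda\,e_{3/2}$. This proves (ii).

For (iii), note that
\[
-\rho'=\big(\tfrac32e_1+\Lambda e_{3/2}\big)\rho .
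\]
Integration gives $I(e_{3/2}\rho)\le\rho/\Lambda$. We also get $0\le-s\rho'/\rho\le\Lambda+3/2$. By the first paragraph and \eqref{kL}, this yields the dilation bound and the two bounds for $M$. Finally, $s\rho''\le(\Lambda+3)|\rho'|$. Thus $L\rho\le0$ by \eqref{kL}, and so $J_\lambda\rho\le\rho$. \qed

\subsection{Proof of Lemma \ref{l2}}

Write $\xi=\xi_1+\xi_2$. By Lemma \ref{l1}(i), the Fourier transforms of $F$, $G$ and $H$ are convolution integrals. The $B_2$ norms of their integrands are at most $C|\hat v(\xi_1)|_{3/2}|\hat w(\xi_2)|_{3/2}$ times $|\xi|$, $|\xi_2|$ and $|\xi_1\xi_2|$, respectively. Since $\epsilon^2\xi^2\le\lambda\le\epsilon^2(1+|\xi|)^2$, Lemma \ref{l1}(ii) gives
\begin{align*}
|\hat E_1|_{3/2}&\le C\min\big(1,\epsilon(1+|\xi|)\big)\big(|\hat F|_2+|\hat G|_2\big),\\
|\hat E_2|_{3/2}&\le2\min\big(\epsilon,|\xi|^{-1}\big)|\hat H|_2 .
\end{align*}
Together with $e^{\delta|\xi|}\le e^{\delta|\xi_1|}e^{\delta|\xi_2|}$, these bounds prove (ii), and they prove (i) for $N$ and $E_1$. For $E_2$ we use
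\[
\min(1,|\xi|^{-1})\,|\xi_1\xi_2|\,e^{\delta|\xi|}\le C(|\xi_1|+|\xi_2|)\,e^{\delta|\xi_1|+\delta|\xi_2|}.
\]
If $\xi_1\xi_2\ge0$, this follows from $|\xi_2|\le|\xi|$. Otherwise it follows from $|\xi|=|\xi_1|+|\xi_2|-2\min(|\xi_1|,|\xi_2|)$.

Suppose that $|f|\le e_{3/2}$ and $|g|\le\rho$. By Lemma \ref{l1}(iii), each of $IM(fg)$, $I(fMg)$ and $I(gMf)$ is bounded by $2\rho/\Lambda$. Hence $F$ and $G$, evaluated at $(W,v)$ or at $(v,W)$, have $\|\cdot\|_{0,\rho}$ norm at most $\frac\theta4\|v\|_{1,\rho}$. Since $J_\lambda\rho\le\rho$, we also have $\|E_1\|_{0,\rho}\le3\|F\|_{0,\rho}+5\|G\|_{0,\rho}$. This proves (iii).

For (iv) we work in the complexified space and write
\[
K_W(1-Q_n)v=\int_{-n}^n\Theta(\xi_2)\hat v(\xi_2)\,d\xi_2,\qquad\Theta(\xi_2)f=K_W(e^{i\xi_2z}f).
\]
The operator $\Theta(\xi_2):B\to X_0$ is norm continuous in $\xi_2$, because translations are continuous in $L^1$. If $\hat W$ is a compactly supported simple function, then $\Theta(\xi_2)$ is compact by Lemma \ref{l1}(i). The general case follows by approximation. Thus $\{\Theta(\xi_2)f:|\xi_2|\le n,\ |f|_{3/2}\le1\}$ is relatively compact. The image of the unit ball lies in its closed convex hull, which is compact. \qed

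\subsection{Proof of Lemma \ref{l3}}

The operator $S(\sigma)$ moves the frequency $\xi$ to $\xi e^{-c\sigma}$. Put $r=|\xi|e^{-c\sigma}$. Since $e_{3/2}(e^{-b\sigma}s)\le e^{3b\sigma/2}e_{3/2}(s)$,
\[
\|S(\sigma)v\|_j\le e^{-(a-3b/2)\sigma}\int(1+r)^je^{\delta r}|\hat v(\xi)|_{3/2}\,d\xi .
\]
The first two estimates follow, because $\int_0^\infty re^{\delta r}\,d\sigma\le e^{\delta|\xi|}/(c\delta)$.

For the weighted norm we use the dilation bound in Lemma \ref{l1}(iii). Including the factor $e^{\sigma/50}$, the total time-dependent factor is
\[
e^{(1/50-a+b(\Lambda+3/2))\sigma}\le e^{2\Lambda\sigma}.
\]
Let $\varphi(\sigma)=e^{2\Lambda\sigma+\delta r}$. As long as $r>n\ge1+2\Lambda C_*$,
\[
-\varphi'=(c\delta r-2\Lambda)\varphi\ge(1+r)\varphi/C_* .
\]
Hence $\int_{\{r>n\}}(1+r)\varphi\,d\sigma\le C_*e^{\delta|\xi|}$. Integration in $\xi$ gives \eqref{high}. \qed

\section{The Limiting Profile and Its Linearization}\label{appB}

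\subsection{Proof of Lemma \ref{l5}}

Equation \eqref{h} is autonomous in $\log\zeta$. At $h=6$ its characteristic equation is $c^2r^2+(5c-6)r-6=0$. For $c=9/20$ the roots are $20$ and a negative number. By the analytic unstable manifold theorem, there is a solution $h=6-\zeta^{20}+\cdots$ given near $0$ by a convergent power series in $\zeta^{20}$.

We claim that this solution exists for all $\zeta>0$ and that $(h,h')\to(0,0)$. The function $q=ch'+2h$ is positive for small $\zeta$ and satisfies
\[
cq'=-\Big(3-\frac hc\Big)q-\Big(\frac2c-1\Big)h^2 .
\]
While $0<h<6$ we have $h'<0$, since $h''<0$ at any zero of $h'$. While $q\ge0$ the function $h$ cannot reach $0$, since the orbit would then be at the equilibrium $(0,0)$.

If $q\ge0$ throughout, then $0<h<6$ and $-2h/c\le h'<0$. The orbit is bounded and $h$ is decreasing, so the orbit converges to $(0,0)$.

Otherwise $q$ becomes negative, and it then stays negative. From that point on $ch'<-2h$, so $h\le6$ and $h\le C\zeta^{-2/c}$. On $\{h\le6\}$ the function
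\[
\mathcal H=\frac{c^2}2h'^2+3h^2-\frac{h^3}3
\]
is at least $\frac{c^2}2h'^2+h^2$, and $\mathcal H'=(h-5c)h'^2$. Thus $\mathcal H'\le C\mathcal H$, and the solution is global. Eventually $h<5c$, after which $\mathcal H$ is nonincreasing. LaSalle's principle gives convergence to $(0,0)$, and the claim follows.

The characteristic roots at $(0,0)$ are $-2/c=-40/9$ and $-3/c$. Hence $|h|+|h'|\le C(1+\zeta)^{-4}$. The orbit is bounded and the vector field is a polynomial vanishing at $(0,0)$. Local existence in complex time therefore extends $h$ holomorphically, with the same bound, to a sector $|\arg\zeta|<\phi_0$. We combine this with the power series near $0$ and extend $h$ evenly. Then $g(\zeta)=\zeta h(\zeta)$ and $\zeta\,dg/d\zeta$ are holomorphic and $O((1+|\zeta|)^{-3})$ in a closed strip $|\operatorname{Im}\zeta|\le3\delta_1$. Their Fourier transforms are bounded by $Ce^{-3\delta_1|\xi|}$.

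With $\tau=1+s$ we have $W_0=-\tau^{-a}g(z\tau^{-c})$, so $\hat W_0(\xi)=-\tau^{c-a}\hat g(\tau^c\xi)$. Since $3/2+c-a=2/5=8c/9$,
\[
|\hat W_0(\xi)|_{3/2}\le C\sup_{\tau\ge1}\tau^{8c/9}e^{-3\delta_1\tau^c|\xi|}\le C|\xi|^{-8/9}e^{-2\delta_1|\xi|}.
\]
Thus $W_0\in X_1$ with $\delta=\delta_1$. The function $\tau\partial_sW_0$ has the same form, with $g$ replaced by $-ag-c\zeta\,dg/d\zeta$. Hence $s\partial_sW_0\in X_1$ as well. \qed

\subsection{Proof of Lemma \ref{l6}}

Write $\mu=\mu_l$, and define $m>0$ by $m(m+1)=6(l+1)$. If $T_lf=g$ with $g$ smooth, then $f\in C^2(0,\infty)$ and
\begin{equation}\label{SL}
s^{-\mu}(s^{\mu+1}f')'+m(m+1)e_2f=g' .
\end{equation}
For $g=0$, infinity is a regular singular point with exponents $0$ and $\mu$. The solutions that tend to zero there form a one-dimensional space. A direct computation gives
\[
T_le_j=(\mu-j)e_j+\frac{(j-m)(j+m+1)}{j+1}\,e_{j+1}.
\]
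That space is therefore spanned by $f_*=\sum_{n\ge0}c_ne_{\mu+n}$, where $c_0=1$ and
\[
c_{n+1}=\frac{(\mu-m+n)(\mu+m+1+n)}{(\mu+1+n)(n+1)}\,c_n .
\]
If $m-\mu$ is not a nonnegative integer, then $c_n\sim C_0n^{\mu-1}$ with $C_0\ne0$. In that case $f_*$ is unbounded as $s\to0$, and $T_l$ is injective.

Suppose that $m-\mu$ is a nonnegative integer. Then $m$ is a rational root of a monic integer polynomial, so $m$ and $\mu$ are integers. This forces $l=1+20j$ and $\mu=2+9j$ for an integer $j\ge0$. The inequality $\mu(\mu+1)\le6(l+1)$ becomes $81j^2-75j-6\le0$, so $j=0$ or $j=1$. For $l=1$ we have $(\mu,m)=(2,3)$ and $f_*=e_2-2e_3$. For $l=21$ we have $\mu=m=11$ and $f_*=e_{11}$.

In either case, suppose that $T_lf=f_*$. Multiply \eqref{SL} by $s^\mu f_*$ and integrate over $(0,\infty)$. The boundary term $s^{\mu+1}(f'f_*-ff_*')$ vanishes at both ends, because $f$ and $sf'$ belong to $B$ and $|f_*|+|sf_*'|\le Ce_\mu$. We obtain
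\[
0=\int_0^\infty s^\mu f_*f_*'\,ds=-\frac\mu2\int_0^\infty s^{\mu-1}f_*^2\,ds,
\]
which is a contradiction. \qed

\end{document}
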